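\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\A{\mathbb{A}}
\def\CP{\mathbb{CP}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\fs{\mathfrak{s}}
\def\ind{\operatorname{ind}}
\def\Ind{\operatorname{Ind}}
\def\BF{\operatorname{BF}}

\begin{document}

\title[Irreducible Spin $4$-Manifolds]
{Irreducible Spin $4$-Manifolds with \\ Vanishing Seiberg-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 9$ we construct an irreducible smooth $4$-manifold which is homeomorphic to the connected sum of $m-1$ copies of the $K3$ surface and $m$ copies of $S^2\times S^2$, and whose Seiberg-Witten and $U(1)$-equivariant Bauer-Furuta invariants all vanish for both orientations. Hence simply connected spin $4$-manifolds do not in general decompose into summands detected by these invariants. We prove irreducibility by computing the spin bordism classes of two dimensional moduli spaces of $SO(3)$ instantons.
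\end{abstract}

\maketitle

\section{Introduction}

A closed smooth $4$-manifold is called irreducible if, in each of its connected sum decompositions, one summand is a homotopy sphere. R. Gompf and T. Mrowka showed that simply connected irreducible $4$-manifolds need not be complex (\cite{GM}). Z. Szab\'o showed that they need not be symplectic (\cite{Sz}), and the knot surgery of R. Fintushel and R. Stern gave many more examples (\cite{FS5}). All these manifolds have non-trivial Seiberg-Witten invariants. This leaves the question whether every simply connected irreducible $4$-manifold, apart from those of very small second Betti number, has a non-trivial Seiberg-Witten invariant for one of its orientations. See \cite{GS,St} for this circle of problems.

The spin case of the question is related to the $11/8$ conjecture, which is known for $|\sigma|\leq 64$ by recent work of T. Liu and Y. Qin (\cite{LQ}). The $11/8$ inequality is preserved by connected sums. So a positive answer for spin manifolds would reduce the conjecture to manifolds with a basic class.

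In this paper we show that the answer is negative for spin manifolds. For every $m\geq 9$ we construct an irreducible smooth manifold $X_m$ homeomorphic to
\[
\#^{m-1}K3\ \#\ \#^m(S^2\times S^2)
\]
whose Seiberg-Witten invariants vanish for all spin$^c$ structures and both orientations (Theorem \ref{main}). The $U(1)$-equivariant stable cohomotopy invariants of S. Bauer and M. Furuta (\cite{BF}) vanish as well. We know of no earlier simply connected spin example with $b_2>2$. The manifolds $X_m$ have odd $b^+$ and satisfy $2\chi+3\sigma=8$. They do not decide whether an irreducible simply connected spin manifold can have even $b^+$ or can satisfy $2\chi<3|\sigma|$.

The outline of the proof is as follows. On a simply connected spin manifold, a two dimensional moduli space of $SO(3)$ instantons with $w_2=w\neq0$ has a canonical spin structure. Its class $e(w)\in\Omega_2^{spin}\cong\Z_2$ is an invariant, and it vanishes on a connected sum if $w$ is non-zero on both summands. We build $X_m$ from three elliptic surfaces, joined along two lens spaces of order $8$. For long necks the moduli space is a union of tori, each of which is non-trivial in $\Omega_2^{spin}$. Two flat connections on the lens space contribute, and their contributions could cancel. We choose the outer pieces so that one of them contributes an even number of tori. It follows that $e(w)=1$ for too many classes $w$ to allow a splitting.

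Several ingredients come from earlier work. Sums along lens spaces, such as the sum of two $K3$ surfaces along $(-2)$-spheres, were proposed by Fintushel and Stern as manifolds out of reach of the usual invariants (see \cite{B2,St}). H. Sasahira used spin bordism classes of Seiberg-Witten moduli spaces, and computed them for connected sums by showing that the gluing tori have the Lie group spin structure (\cite{S1}). We use the instanton counterpart of this technique. Torsion valued instanton invariants of a different kind were defined in \cite{FS2}, and their behavior under splitting along lens spaces was studied in \cite{S2}. The localization at reducible connections near an embedded sphere in Lemma \ref{three} follows the method of \cite{FS3}.

\section{Moduli spaces of instantons}

In this section we collect the facts about anti-self-dual (ASD) connections that we need. We refer to \cite{DK,D2,MMR} for details. We identify homology and cohomology by Poincar\'e duality.

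\subsection{Closed manifolds}

Let $X$ be a closed, oriented, simply connected spin $4$-manifold with $b^+(X)>1$. For $w\in H^2(X;\Z_2)$ with integral lift $c$, put $q(w)=c^2/2 \bmod 2$. Then $q(w+w')=q(w)+q(w')+w\cdot w'$. An $SO(3)$ bundle $E$ on $X$ is determined by $w=w_2(E)$ and $p_1(E)$, subject only to $p_1(E)\equiv 2q(w) \bmod 4$. We always assume $w\neq0$. The moduli space $\cM(E)$ of ASD connections has formal dimension
\[
d(E)=-2p_1(E)-3(1+b^+(X)).
\]
We call a metric good if all ASD connections on the bundles $E'$ with $w_2(E')=w$ and $d(E')\leq d(E)$ are irreducible and regular. Generic metrics are good. Suppose that $d(E)\leq4$. Then $\cM(E)$ is a closed orientable manifold for each good metric. Any two good metrics give moduli spaces which are joined by a compact parameterized moduli space in $\cB^*\times[0,1]$. Here $\cB^*$ is the space of gauge equivalence classes of irreducible connections on $E$.

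Let $\E\to\cB^*\times X$ be the universal bundle, put $\mu(\alpha)=-\frac14p_1(\E)/\alpha$, and let $x$ be the class of a point. The Donaldson invariant $D^c_X$ evaluates polynomials in the classes $\mu(\alpha)$ on the moduli spaces with $w\equiv c$. We write $E(n)$ for the minimal elliptic surface over $\CP^1$ with a section and Euler number $12n$, and $F$ for its fiber class. It has $b^+=2n-1$ and $\sigma=-8n$, its sections have square $-n$, and it is spin for $n$ even.

\begin{theorem}[\cite{KM,Li,FS4}]\label{series}
For even $n\geq2$ and $\alpha\in H_2(E(n);\R)$,
\[
D^c_{E(n)}\Big(\big(1+\frac x2\big)e^{\alpha}\Big)=
\begin{cases}
\pm e^{\alpha^2/2}\cosh^{n-2}(F\cdot\alpha)& (c\cdot F\text{ odd}),\\
\pm e^{\alpha^2/2}\sinh^{n-2}(F\cdot\alpha)& (c\cdot F\text{ even}).
\end{cases}
\]
\end{theorem}

\begin{corollary}\label{values}
Let $n\geq 2$ be even and let $0\neq v\in H^2(E(n);\Z_2)$.

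$(1)$ A bundle with $w_2=v$ and $d=0$ exists if and only if $q(v)\equiv n/2$. The number of points of its moduli space is odd if $v\cdot F=1$. It is even if $v\cdot F=0$ and $n>2$.

$(2)$ Let $S$ be a section of $E(8)$. If $w_2(E)=v$ and $d(E)=4$, then $\langle\mu(S)^2+\mu(x),[\cM(E)]\rangle=0$.
\end{corollary}

\begin{proof}
For fixed $v$ the dimensions are all congruent modulo $8$. In $(1)$ we need $p_1=-3n$, and the signed count is the constant term of the series. In $(2)$, let $f(t)$ be the series evaluated at $\alpha=tS$. Then $D^c(x)=2f(0)$ and $D^c(S^2)=f''(0)$. Both $e^{-4t^2}\cosh^6t$ and $e^{-4t^2}\sinh^6t$ satisfy $f''(0)+2f(0)=0$.
\end{proof}

\subsection{Manifolds with lens space ends}\label{ends}

Let $D$ be the disk bundle of Euler number $-8$ over a sphere $S$. Its boundary is $L=S^3/\Z_8$, where the generator $g$ acts on $\C^2$ by $(\zeta,\zeta)$, $\zeta=e^{2\pi i/8}$. Let $C$ be the plumbing of a chain $c_1,\dots,c_7$ of $(-2)$-spheres. Its boundary is the quotient of $S^3$ by $(\zeta,\zeta^{-1})$. We identify $\partial C$ with $-L$ by conjugating the second coordinate. Up to inversion, the meridian of $S$ is $g$ and that of $c_k$ is $g^k$.

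Let $\rho_j$ be the flat $SO(3)$ connection on $L$ whose holonomy along $g$ is the rotation by $2\pi j/8$. The flat connections with $w_2\neq0$ are $\rho_1$ and $\rho_3$. They are non-degenerate and have stabilizer $SO(2)$.

By a piece we mean a compact oriented $4$-manifold $W$ with $b_1=0$ whose boundary components are copies of $\pm L$, with round cylindrical ends attached. By an instanton on $W$ we mean a finite energy ASD connection whose limit on each end is $\rho_1$ or $\rho_3$. We count instantons up to isomorphism. The index $\ind A=\dim H^1_A-\dim H^0_A-\dim H^2_A$ of the deformation complex on the orbifold compactification is
\begin{equation}\label{index}
\ind A=-2p_1(A)-3(1+b^+(W))+\sum_{\text{ends}}(1\pm r_j),\qquad r_j=\frac{j(8-j)}4-1.
\end{equation}
Here $p_1(A)$ is the Chern-Weil integral, and the term $1\pm r_j$ belongs to an end $\pm L$ with limit $\rho_j$. This is the orbifold index formula (see \cite{FS1}), with $r_j=\frac28\sum_{k=1}^7\cot^2(\pi k/8)\sin^2(\pi jk/8)$. We call $A$ regular if $H^2_A=0$. A non-flat instanton on $\R\times L$ is irreducible and regular. It has index at least $1$, because translations act non-trivially.

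If $W$ has one end, let $\tilde\cB(W)$ be the space of connections which are exponentially asymptotic to $\rho_j$, modulo gauge transformations which tend to the identity. The stabilizer $SO(2)$ of $\rho_j$ acts on $\tilde\cB(W)$. The linearized ASD equation defines an equivariant index bundle $\tilde I$ on $\tilde\cB(W)$ of rank $\ind+1$. The instantons in $\tilde\cB(W)$ form the framed moduli space. At a regular instanton it is a manifold with tangent space $\tilde I$.

Let $X$ be obtained by joining pieces along $k$ necks $[0,T]\times L$, and let $E$ be a bundle with $w_2(E)$ non-zero on each neck. We use the standard compactness and gluing theorems in the following form (\cite[Chapters 3--5]{D2}, \cite[Chapter 7]{DK}, \cite{MMR}).

\medskip
\noindent{\bf Compactness.} A sequence of ASD connections on $E$ with $T\to\infty$ has a subsequence which converges to a broken instanton. This consists of an instanton $A_W$ on each piece, non-flat instantons $B_\nu$ on copies of $\R\times L$, and bubbles of total charge $\beta\geq0$. We have
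\begin{equation}\label{broken}
d(E)=\sum_W\ind A_W+k+\sum_\nu(\ind B_\nu+1)+8\beta .
\end{equation}
The same holds for a sequence of instantons of fixed index on a single piece, with that index in place of $d(E)$ and with $k=0$.

\medskip
\noindent{\bf Gluing.} Suppose that $X$ consists of a central piece and one-ended pieces $W_1,\dots,W_k$. Let $A_0$ be an irreducible regular instanton of index $0$ on the central piece, and fix framings of its limits. Let $K_i$ be a precompact open set of regular points in a framed moduli space of $W_i$. For large $T$ there is a gluing map, which is an open embedding of $\prod K_i$ into the regular irreducible ASD connections on $X$. The images for different $A_0$ are disjoint. A sequence which converges, without cylinders or bubbles, to $A_0$ and points of the $K_i$ eventually lies in the image.

Cutting off and splicing with $A_0$ also defines a map to $\cB^*$ on any compact subset of $\prod\tilde\cB(W_i)$. By linear gluing, it pulls the index bundle of $X$ back to $\bigoplus\tilde I_i$. Over $\prod K_i$, this map and this isomorphism are homotopic to the gluing map and its derivative.

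\subsection{Instantons on $D$ and $C$}

The manifolds $D$ and $C$ are simply connected and negative definite. So their reducible ASD connections correspond to the pairs $\pm\xi$ of integral cohomology classes, and $p_1=\xi^2$. Let $\lambda_k$ be the reducible connection on $D$ with $\xi\cdot S=k>0$. Let $\kappa$ be the one on $C$ with $\xi\cdot c_1=1$ and $\xi\cdot c_2=\dots=\xi\cdot c_7=0$. The limits of $\lambda_1,\lambda_3,\kappa$ are $\rho_1,\rho_3,\rho_1$.

\begin{lemma}\label{caps}
There are metrics on $D$ and $C$ for which all instantons are regular and have index at least $-1$. Moreover the following hold.

$(1)$ On $D$ every index is congruent to $3$ modulo $4$. The only instanton of index $-1$ is $\lambda_1$, and the only reducible instanton of index $3$ is $\lambda_3$.

$(2)$ On $C$ the only instanton of index $-1$ with the same $w_2$ as $\kappa$ is $\kappa$.
\end{lemma}

\begin{proof}
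Both manifolds have asymptotically locally Euclidean metrics whose scalar curvature and self-dual Weyl curvature vanish (\cite{Le,GH}). Cut these off far out so that they become flat near infinity. The two curvature terms are then arbitrarily small in $L^2$, and the ends are conformally cylindrical. An element of $H_A^2$ is an $L^2$ harmonic self-dual form with coefficients in the bundle, and this is a conformally invariant notion. It vanishes by the Weitzenb\"ock formula and the Kato and Sobolev inequalities. So all instantons are regular, and irreducible ones have index at least $0$.

By (\ref{index}), for odd $k$ we have $\ind\lambda_k=k^2/4-2+r_j$, where $k\equiv\pm j\bmod 8$. This is $-1$ for $k=1$, is $3$ for $k=3$, and is at least $7$ otherwise. Two connections on $D$ with the same limit define a bundle on the double $S^2\times S^2$ of $D$, and this bundle has even $p_1$. So their indices agree modulo $4$. This proves $(1)$.

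Identify $H^2(C;\Z)$ with the weight lattice $\Z^8/(1,\dots,1)$ of $A_7$. Restriction to $H^2(L;\Z)=\Z_8$ is the sum of the coordinates. On the coset $j\in\{1,3\}$ the minimum of $-\xi^2$ is $j(8-j)/8$. It is attained exactly at the sums of $j$ distinct basis vectors. By (\ref{index}) the reducible connection has index $2(-\xi^2-j(8-j)/8)-1$. This is at least $-1$, with equality only for these sums. They are pairwise distinct modulo $2$, and $(2)$ follows.
\end{proof}

\section{Spin structures on instanton moduli spaces}

In this section $X$ is a closed, oriented, simply connected spin $4$-manifold with $b^+(X)>1$.

\subsection{The index bundle}

Let $I$ be the index bundle over $\cB^*$ of the operators $d_A^*+d_A^+$. Its restriction to a regular moduli space is the stable tangent bundle.

\begin{proposition}\label{spin}
Suppose that $w_2(E)\neq0$ and that $d(E)$ is even. Then $I$ is orientable, and for each orientation it has exactly one spin structure.
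\end{proposition}

\begin{proof}
Akbulut, Mrowka and Ruan proved that $\cB^*$ is simply connected whenever $w_2(E)\neq w_2(X)$ (\cite{AMR}). So it is enough to show that $w_2(I)$ vanishes on every compact family of connections.

For an $SU(2)$ bundle $V$ on $X$, let $\delta^V$ be the family of real Dirac operators from $(S^-\otimes V)_\R\otimes E$ to $(S^+\otimes V)_\R\otimes E$. For $V=S^+$ its index is $I$. For trivial $V$ it is a quaternionic linear family, so its index $I_0$ is spin and has real rank divisible by $4$.

The bundle $S^+$ is trivial outside a ball around a point $x$. We may deform the connections on $E$ to be flat on a larger ball. By excision, $I-I_0$ is then the corresponding difference on $S^4$ for product connections with fiber $\E_x=\E|_{\cB^*\times\{x\}}$. Hence $I=I_0+r\E_x$ for an integer $r$. Comparing ranks gives $3r\equiv d(E)\bmod4$. Thus $r$ is even, and $w_2(I)=rw_2(\E_x)=0$.
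\end{proof}

\subsection{The invariant}

Suppose that $d(E)=2$. For a good metric, Proposition \ref{spin} gives a spin structure on the closed surface $\cM(E)$. The stable tangent bundle of a parameterized moduli space is $I\oplus\R$. So the spin bordism class of $\cM(E)$ does not depend on the metric. It does not depend on the orientation of $I$ either, since $\Omega^{spin}_2\cong\Z_2$.

\begin{definition}
Let $w\neq0$ be the second Stiefel-Whitney class of a bundle $E$ with $d(E)=2$. We define $e_X(w)\in\Z_2$ to be the spin bordism class of $\cM(E)$.
\end{definition}

\begin{proposition}\label{vanish}
Suppose that $X=Y_1\#Y_2$ and that $w$ is non-zero on both $Y_1$ and $Y_2$. Then $e_X(w)=0$.
\end{proposition}

\begin{proof}
Each $Y_i$ is simply connected and spin, with $b_2>0$. So $b^+(Y_i)>0$ by Donaldson's theorem \cite{D1}. For generic metrics, every ASD connection on $Y_i$ with $w_2=w|_{Y_i}$ is irreducible and regular, and so lies in a moduli space of non-negative dimension. Pinch the neck as in \cite[\S9.3]{DK}. If $\cM(E)$ stayed non-empty, we would obtain such connections on both summands, with dimensions satisfying $d_1+d_2+3\leq d(E)=2$. This is impossible. The same argument applies to the lower dimensional moduli spaces. So the pinched metric is good and $\cM(E)$ is empty.
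\end{proof}

\section{Examples}

\subsection{Construction}

Fix $m\geq9$ and put $b=m-8$. We realize $E(n)$ as the minimal resolution of $y^2=z^3+f(t)z$, where $f$ is a binary form of degree $4n$ with roots of multiplicity at most $3$.

Let $Z=E(8)$ be given by a form with simple roots, and let $S$ be the zero section. A neighborhood of $S$ is a copy of $D$. Let $Z^\circ$ be the complement of its interior. Each singular fiber consists of two $(-2)$-spheres. One of them meets $S$ once, so $Z^\circ$ is simply connected. The other lies in $Z^\circ$.

Let $M=E(2b)$ be given by a form with two triple roots. They give two fibers of type $\tilde E_7$. Each consists of a chain $c_1,\dots,c_7$ and a sphere $c_0$ meeting $c_4$, and
\[
F=c_1+2c_2+3c_3+4c_4+3c_5+2c_6+c_7+2c_0 .
\]
In particular, for each of the two chains,
\begin{equation}\label{wu}
c_1+c_3+c_5+c_7\equiv F\mod 2 .
\end{equation}
We number the chains so that the zero section meets $c_1$. Let $M^\circ$ be the complement of open neighborhoods of the two chains. We define
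\[
X=X_m=Z^\circ\cup_L M^\circ\cup_L Z^\circ .
\]

We also use the closed manifold $N=D\cup_LC$. It is simply connected and negative definite of rank $8$, so its form is diagonal (\cite{D1}). The chain embeds in the diagonal lattice in only one way. Thus in a suitable diagonal basis,
\begin{equation}\label{basis}
c_k=e_k-e_{k+1},\qquad S=e_1+\dots+e_8 .
\end{equation}

\begin{lemma}\label{topology}
The manifold $X$ is simply connected and spin. It is homeomorphic to $\#^{m-1}K3\ \#\ \#^m(S^2\times S^2)$.
\end{lemma}

\begin{proof}
Since $M$ is simply connected, $\pi_1(M^\circ)$ is normally generated by the fundamental groups of its two boundary components. These die in $Z^\circ$. So $\pi_1(X)=1$.

The lens space $L$ has two spin structures. The one which extends over $D$ differs from the one which extends over $C$, because $N$ is not spin. By (\ref{wu}), the sum of the eight odd numbered spheres in the two chains is zero modulo $2$. So there is a class in $H^1(M^\circ;\Z_2)$ which is non-zero on their meridians, and hence on both boundary components. Twist the spin structure of $M$ by this class. The resulting spin structure on $M^\circ$ agrees with that of $Z$ on both lens spaces. So $X$ is spin.

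Finally $b^+(X)=30+(4b-1)=4m-3$ and $\sigma(X)=-126-16b+14=-16(m-1)$. The last assertion follows from Freedman's theorem \cite{F}.
\end{proof}

\begin{proposition}\label{BFzero}
For both orientations of $X$ and every spin$^c$ structure $\fs$, the $U(1)$-equivariant Bauer-Furuta invariant $\BF(X,\fs)$ is zero. Hence all Seiberg-Witten invariants vanish.
\end{proposition}

\begin{proof}
The Seiberg-Witten Floer spectrum of $L$ is a sphere (\cite{M1}). So, by the gluing theorem of \cite{M2}, the invariant of a manifold split along $L$ is the smash product of the relative invariants of the two sides.

Consider the spin$^c$ structures on $N$ with first Chern class $\sum\pm e_k$. Their invariants are equivalences (\cite{B1}). By (\ref{basis}) their Chern classes take all even values from $-8$ to $8$ on $S$, so they restrict onto all spin$^c$ structures of $L$. For each neck choose one which agrees with $\fs$ on $L$, and use it to extend $\fs$ over $D$ and $C$. Regrouping the relative invariants gives, up to an equivalence,
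\[
\BF(X,\fs)=\BF(Z,\fs_1)\wedge\BF(M,\fs_0)\wedge\BF(Z,\fs_2).
\]
Apply Witten's argument for K\"ahler surfaces (\cite{W}) to $E(n)$, using a holomorphic $2$-form which vanishes on $n-2$ smooth fibers. It shows that suitably perturbed equations have no solution unless the first Chern class is $kF$ with $|k|\leq n-2$. So the invariant vanishes for all other classes.

If the middle factor is non-zero, the Chern class of $\fs_0$ therefore vanishes on the chains. Then all signs in $\sum\pm e_k$ are equal, and the Chern class of $\fs_1$ has the value $\pm8$ on $S$. Hence the first factor is zero.

The manifold $-X$ contains a sphere of square $2$. So $(-X)\#\overline{\CP^2}$ has a $\CP^2$ summand. The invariants of $\CP^2$ vanish, since it has positive scalar curvature and $b^+>0$. By the connected sum and blow-up formulas of \cite{B1}, those of $-X$ vanish too.
\end{proof}

\subsection{Instantons on the pieces}

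\begin{lemma}\label{generic}
For generic metrics on $Z^\circ$ and $M^\circ$, every instanton is regular and has trivial stabilizer. There are finitely many instantons of index $0$.
\end{lemma}

\begin{proof}
The limiting holonomy of an instanton along $g$ has order $8$. In $Z^\circ$ the loop $g$ is null-homotopic. In $M^\circ$ the loop $g^4$ bounds a disk in $c_0$. So no instanton is flat.

Suppose that the holonomy lies in $O(2)\subset SO(3)$. An element of order $8$ lies in $SO(2)$, and the boundary loops normally generate the fundamental group. So the holonomy lies in $SO(2)$. Since $b^+>0$, a generic metric has no non-flat ASD connection of this kind. The generic metrics theorem now gives regularity (\cite{FU}; see \cite[\S2]{KM} for non-trivial fundamental groups). Finiteness follows from (\ref{broken}).
\end{proof}

We fix such metrics, and the metrics of Lemma \ref{caps} on $D$ and $C$.

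For a connection $A$ on $Z^\circ$ with limit $\rho_j$, let $v(A)\in H^2(Z;\Z_2)$ be the second Stiefel-Whitney class of the bundle obtained by attaching $\lambda_j$. For a connection on $M^\circ$ with both limits $\rho_1$, define $v(A)\in H^2(M;\Z_2)$ by attaching two copies of $\kappa$. These classes are well defined, because the stabilizer of $\rho_j$ is connected.

For the same reason, two connections with the same limits on a piece $W$ have a relative second Stiefel-Whitney class in $H^2(W,\partial W;\Z_2)=H_2(W;\Z_2)$. If we replace one by the other in a glued bundle, $w_2$ changes by the image of this class. Since $H^1(D;\Z_2)=H^1(C;\Z_2)=0$, the maps
\begin{equation}\label{inject}
H_2(Z^\circ;\Z_2)\to H_2(Z;\Z_2),\qquad H_2(M^\circ;\Z_2)\to H_2(M;\Z_2)
\end{equation}
are injective. Their images are the orthogonal complements of the removed spheres. Hence, for given limits, $w_2$ of a glued bundle depends on $A$ only through $v(A)$.

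Let $n_j(v)$ be the number of instantons $A$ of index $0$ on $Z^\circ$ with limit $\rho_j$ and $v(A)=v$. Let $n_M(v)$ be the corresponding number for $M^\circ$, with both limits $\rho_1$. Put
\begin{align*}
\A_Z&=\{v\in H^2(Z;\Z_2)\mid v\cdot S=v\cdot F=1\},\\
\A_M&=\{v\in H^2(M;\Z_2)\mid v\text{ restricts to }w_2(\kappa)\text{ on both copies of }C\}.
\end{align*}
These are affine spaces. The first contains $S+F$ and the second contains the zero section. By (\ref{wu}), every $v\in\A_M$ satisfies $v\cdot F=1$.

\begin{lemma}\label{one}
The number $n_1(v)$ is odd if and only if $v\in\A_Z$ and $q(v)=0$. The number $n_M(v)$ is odd if and only if $v\in\A_M$ and $q(v)\equiv b$.
\end{lemma}

\begin{proof}
Attaching $\lambda_1$ to an instanton of index $0$ gives a bundle on $Z$ with $d=0$ and $v\cdot S=1$. So $n_1(v)=0$ unless $q(v)=0$ and $v\cdot S=1$. Assume these conditions, and stretch $Z$ along $\partial D$. By (\ref{broken}) and Lemmas \ref{caps} and \ref{generic}, a limit of points of the zero dimensional moduli space consists of $\lambda_1$ and an instanton of index $0$ on $Z^\circ$, with no cylinders or bubbles. The moduli spaces of negative dimension are empty. The framed moduli space of $\lambda_1$ is a point. So for a long neck the metric is good and the moduli space has $n_1(v)$ points. Now apply Corollary \ref{values} $(1)$.

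The proof for $M$ is the same, with two necks and with Lemma \ref{caps} $(2)$.
\end{proof}

The next lemma is the reason for taking $S$ to be a section of $E(8)$.

\begin{lemma}\label{three}
The number $n_3(v)$ is even for every $v$.
\end{lemma}

\begin{proof}
We may assume $n_3(v)\neq0$. Attaching $\lambda_3$ gives a bundle $E$ on $Z$ with $w_2(E)=v$ and $d(E)=4$. We will evaluate
\[
\Omega=4(\mu(S)^2+\mu(x)),\qquad x\in S,
\]
on $\cM=\cM(E)$ for a long neck.

The class $\Omega$ is pulled back from the homotopy quotient $\cB_S$ of the space of connections on $E|_S$ by its gauge group. The orbit of $\lambda_k|_S$ gives a copy of $BSO(2)$ in $\cB_S$. Let $u$ generate $H^2(BSO(2);\Z)$ and let $s$ generate $H^2(S;\Z)$. Over this copy the universal bundle has $p_1=(ks+u)^2$, and therefore
\begin{equation}\label{weight}
\Omega=(k^2-1)u^2 .
\end{equation}
Take a neighborhood $U\subset\cB_S$ which deformation retracts onto the copy with $k=1$. Then $\Omega|_U=0$ and $H^3(U;\Q)=0$. So $\Omega$ lifts uniquely to $H^4(\cB_S,U;\Q)$.

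For $j=1,3$ let $\cN_j$ be the framed moduli space of instantons of index $3$ on $D$ with limit $\rho_j$. By Lemma \ref{caps} it is a smooth $4$-manifold. The action of $SO(2)$ on $\cN_1\sqcup\cN_3$ is free except at the single fixed point $\lambda_3\in\cN_3$. Consider a sequence which leaves every compact subset of $\cN_j$. By (\ref{broken}) it has no bubbles, and its limit on $D$ has index less than $3$. This limit must be $\lambda_1$. So there is a compact invariant codimension zero submanifold $K_j\subset\cN_j$ such that restriction to $S$ maps the complement of its interior into $U$. We take $\lambda_3$ in the interior of $K_3$.

Now stretch the neck of $Z$. By (\ref{broken}) and Lemma \ref{caps} $(1)$, a limit of points of $\cM$ has no bubbles and is of one of two kinds. Either its component on $D$ is $\lambda_1$, or it consists only of an instanton of index $3$ on $D$ and an instanton of index $0$ on $Z^\circ$. Hence, for a long neck, $\cM$ contains finitely many disjoint glued copies of components of $K_1$ and $K_3$, and the complement of their interiors is mapped into $U$. The lower moduli spaces are empty. The glued solutions are regular, so this description persists under a small perturbation to a good metric.

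It follows that $\langle\Omega,[\cM]\rangle$ is a sum of terms $\langle\Omega,[K,\partial K]\rangle$, one for each glued component $K$, oriented as a subset of $\cM$. The map $(K,\partial K)\to(\cB_S,U)$ factors through the homotopy quotient by $SO(2)$. So we can compute these terms by the localization formula \cite{AB}. If $K$ does not contain $\lambda_3$, the term is zero. At $\lambda_3$ the two tangent weights are $\pm1$, so by (\ref{weight}) the term is $\pm8u^2/u^2=\pm8$.

The component of $\lambda_3$ occurs exactly $n_3(v)$ times. By Corollary \ref{values} $(2)$ the sum is zero. Hence $n_3(v)$ is even.
\end{proof}

\subsection{Calculation of the invariant}

Let $E$ be a bundle on $X$ with $d(E)=2$ such that $w=w_2(E)$ is non-zero on both necks. In (\ref{broken}) we have $k=2$. So every limit consists of three instantons $A_1,A_0,A_2$ of index $0$ on $Z^\circ,M^\circ,Z^\circ$, with no cylinders or bubbles. The lower moduli spaces are empty. The framed moduli space of $A_i$ $(i=1,2)$ is a free $SO(2)$-orbit $O_i$. Therefore, for long necks, the metric is good and $\cM(E)$ is a disjoint union of tori $O_1\times O_2$. There is one torus for each triple of index $0$ instantons with matching limits whose glued bundle has $w_2=w$.

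\begin{lemma}\label{torus}
Each of these tori is non-trivial in $\Omega_2^{spin}$.
\end{lemma}

\begin{proof}
Let $A$ be $A_1$ or $A_2$, with limit $\rho_j$. We first show that the component of $A$ in $\tilde\cB(Z^\circ)$ contains a fixed point of $SO(2)$. Let $E'$ be the bundle on $Z$ obtained by attaching $\lambda_j$, and put $v=w_2(E')$. We look for an integral lift $c$ of $v$ with
\[
c\cdot S=j,\qquad c^2=p_1(E').
\]
Adding a multiple of $2F$ to any lift gives the first equation, and the second always holds modulo $4$. Since $v\cdot S=1$, the class $v$ is neither $0$ nor $S$. So there is an integral class $y$ with $y\cdot S=0$ and $c\cdot y$ odd. Adding $2y$ changes $c^2$ by $4$ modulo $8$, so we can arrange the second equation modulo $8$.

The lattice spanned by $c$ and $S$ has odd determinant, so it is non-degenerate. Its orthogonal complement is even and indefinite of rank $92$, and its discriminant group has at most two generators. So the complement contains a hyperbolic plane (\cite[Corollary 1.13.5]{N}). Adding twice a vector of this plane changes $c^2$ by an arbitrary multiple of $8$. This gives the required $c$.

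Thus $E'$ is the sum of $\R$ and a line bundle of class $c$. Over $D\simeq S^2$ this splitting is homotopic to that of $\lambda_j$, since the degrees agree. So $\lambda_j$ extends over $Z$ as a reducible connection, which need not be ASD. Its restriction to $Z^\circ$ is the required fixed point $R$.

Choose a path from $R$ to $A$ and rotate it. We get an equivariant map from a disk $\Delta$ to $\tilde\cB(Z^\circ)$ which sends $\partial\Delta$ diffeomorphically onto the orbit $O$ of $A$. The pull-back of $\tilde I$ is equivariantly isomorphic to $\Delta\times\tilde I_R$.

The virtual representation $\tilde I_R$ has real dimension $1$. Its fixed part is the index of the framed abelian deformation complex, which is $-b^+(Z^\circ)=-15$. The rest is a multiple of the weight one representation $\C$. Hence
\[
\tilde I_R=8\,\C-15\,\R .
\]
On $\partial\Delta$, the invariant stable framing of $TO$ differs from the framing which extends over $\Delta$ by the loop given by this representation. This loop is $8$ times the generator of $\pi_1(SO)=\Z_2$, so it is trivial. Therefore the spin structure of $\tilde I$ over $\Delta$ induces the Lie group spin structure on the circle $O$.

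Do this for both $A_1$ and $A_2$, and splice with $A_0$. We obtain a map $\Delta_1\times\Delta_2\to\cB^*$ which pulls $I$ back to $\tilde I_1\oplus\tilde I_2$. Since $\Delta_1\times\Delta_2$ is contractible, the spin structure of Proposition \ref{spin} pulls back to the product of the two above. So $O_1\times O_2$ has the Lie group spin structure, which generates $\Omega^{spin}_2$.
\end{proof}

Put $\A=\A_Z\times\A_M\times\A_Z$. Given $(v_1,v_0,v_2)\in\A$, take connections on the three pieces with limits $\rho_1$ and with these classes, and glue them. Let $\Phi(v_1,v_0,v_2)\in H^2(X;\Z_2)$ be the second Stiefel-Whitney class of the result. By the discussion of (\ref{inject}), $\Phi$ is a well defined affine map. Its linear part is induced by the inclusions of the pieces into $X$.

\begin{proposition}\label{nonzero}
If $(v_1,v_0,v_2)\in\A$ satisfies
\begin{equation}\label{quadrics}
q(v_1)=q(v_2)=0,\qquad q(v_0)\equiv b ,
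\end{equation}
then $e_X(\Phi(v_1,v_0,v_2))=1$.
\end{proposition}

\begin{proof}
Put $w=\Phi(v_1,v_0,v_2)$. By Lemma \ref{one} there is an odd number of triples of index $0$ instantons with limits $\rho_1$ and classes $v_1,v_0,v_2$. In particular $w$ belongs to a bundle with $d=2$. By Lemma \ref{torus}, we must show that the number of all other triples which give $w$ is even.

The glued class depends on an outer instanton $A$ only through its limit and $v(A)$. So by Lemma \ref{three} the triples with limit $\rho_3$ on at least one neck are even in number.

It remains to consider classes $(v_1',v_0',v_2')$ which give $w$ and for which $n_1(v_1')n_M(v_0')n_1(v_2')$ is odd. By Lemma \ref{one} they lie in $\A$ and satisfy (\ref{quadrics}). For $i=1,2$ the classes $v_i$ and $v_i'$ agree on $Z^\circ$, so they differ by $0$ or $S$. Both have the value $1$ on $F$, so $v_i'=v_i$.

Similarly $v_0'-v_0$ is a sum of spheres in the two chains, and it is orthogonal to all these spheres. The radical of the mod $2$ form of a chain is spanned by $c_1+c_3+c_5+c_7$. So by (\ref{wu}) the difference is $0$ or $F$. But $q(v_0+F)=q(v_0)+1$. Hence $v_0'=v_0$.
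\end{proof}

\subsection{Irreducibility}

\begin{lemma}\label{large}
The image of $\Phi$ is an affine hyperplane $\{\gamma=1\}$, where $\gamma$ is a linear function on $H^2(X;\Z_2)$. If $\alpha$ and $\beta$ are linear functions such that the equations $\alpha=\beta=\gamma=1$ have a solution, then they have a solution $w$ with $e_X(w)=1$.
\end{lemma}

\begin{proof}
We use $\Z_2$ coefficients. The vector space underlying $\A_M$ is $H_2(M^\circ)$, and the one underlying $\A_Z$ is $\{S,F\}^\perp$. We have $H_2(Z^\circ)=S^\perp=\{S,F\}^\perp\oplus\langle S\rangle$. The class $S$ is the image of the generator of $H_2(L)$, so in $X$ it comes from $H_2(M^\circ)$. Hence the linear part of $\Phi$ has the same image as
\[
H_2(Z^\circ)\oplus H_2(M^\circ)\oplus H_2(Z^\circ)\longrightarrow H_2(X).
\]
By the Mayer-Vietoris sequence, the cokernel is the kernel of $H_1(L)\oplus H_1(L)\to H_1(M^\circ)$. This map is non-zero by the proof of Lemma \ref{topology}. So the image of $\Phi$ has codimension at most $1$. It does not contain $0$, since its elements are non-zero on the necks. This proves the first assertion.

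For the second, choose a point $(v_1,v_0,v_2)\in\A$ at which $\alpha\circ\Phi=\beta\circ\Phi=1$. The intersection form has rank $92$ on $\{S,F\}^\perp$. The space $H_2(M^\circ)$ has dimension at least $22-14$, and its radical is contained in $\{0,F\}$, as in the preceding proof. So the form has rank at least $7$ there.

In each of the three factors, the translations which preserve $\alpha\circ\Phi$ and $\beta\circ\Phi$ form a subspace of codimension at most $2$. Passing to this subspace lowers the rank of the form by at most $4$, so the form remains non-zero. Hence $q$ takes both values on each coset of the subspace. We can therefore change the three coordinates separately so that (\ref{quadrics}) holds, and apply Proposition \ref{nonzero}.
\end{proof}

\begin{theorem}\label{main}
For every $m\geq9$, the manifold $X_m$ is an irreducible, simply connected, closed spin $4$-manifold homeomorphic to $\#^{m-1}K3\ \#\ \#^m(S^2\times S^2)$. Its Seiberg-Witten invariants and its $U(1)$-equivariant Bauer-Furuta invariants vanish for all spin$^c$ structures and both orientations.
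\end{theorem}

\begin{proof}
By Lemma \ref{topology} and Proposition \ref{BFzero}, only irreducibility remains. Suppose that $X=Y_1\#Y_2$ and that neither summand is a homotopy sphere. The summands are simply connected with non-zero even unimodular forms. So $H^2(X;\Z_2)=V_1\oplus V_2$, where $V_i=H^2(Y_i;\Z_2)$ has dimension at least $2$.

Choose a non-zero linear function $\beta$ which vanishes on $V_2$. At least three non-zero linear functions vanish on $V_1$, so we can choose one of them, $\alpha$, with $\alpha\neq\beta+\gamma$. Then no odd number of the functions $\alpha,\beta,\gamma$ add up to zero. So the equations $\alpha=\beta=\gamma=1$ have a solution. By Lemma \ref{large} they have a solution $w$ with $e_X(w)=1$. This class lies in neither $V_1$ nor $V_2$, so it is non-zero on both summands. This contradicts Proposition \ref{vanish}.
\end{proof}

\begin{corollary}
The spin manifold $X_m$ is not a connected sum of manifolds each of which either has $b_2\leq2$ or has a non-trivial Seiberg-Witten or $U(1)$-equivariant Bauer-Furuta invariant for one of its orientations.
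\end{corollary}

\begin{proof}
By Theorem \ref{main}, all summands but one are homotopy spheres. By \cite{B1} the remaining summand has the same invariants as $X_m$, and it has the same second Betti number.
\end{proof}

\begin{thebibliography}{AMR}

\bibitem[AMR]{AMR} S. Akbulut, T. Mrowka and Y. Ruan, \emph{Torsion classes and a universal constraint on Donaldson invariants for odd manifolds}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).

\bibitem[B1]{B1} S. Bauer, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: II}, Invent. Math. 155 (2004).

\bibitem[B2]{B2} S. Bauer, \emph{Refined Seiberg-Witten invariants}, arXiv:math/0312523.

\bibitem[BF]{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg-Witten invariants: I}, Invent. Math. 155 (2004).

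\bibitem[D1]{D1} S. K. Donaldson, \emph{An application of gauge theory to four dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem[D2]{D2} S. K. Donaldson, \emph{Floer homology groups in Yang-Mills theory}, Cambridge University Press, 2002.

\bibitem[DK]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS1]{FS1} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, \emph{2-torsion instanton invariants}, J. Amer. Math. Soc. 6 (1993).

\bibitem[FS3]{FS3} R. Fintushel and R. Stern, \emph{Donaldson invariants of 4-manifolds with simple type}, J. Differential Geom. 42 (1995).

\bibitem[FS4]{FS4} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth 4-manifolds}, J. Differential Geom. 46 (1997).

\bibitem[FS5]{FS5} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).

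\bibitem[FU]{FU} D. Freed and K. Uhlenbeck, \emph{Instantons and four-manifolds}, Springer, 1984.

\bibitem[F]{F} M. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[GH]{GH} G. W. Gibbons and S. W. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B 78 (1978).

\bibitem[GM]{GM} R. Gompf and T. Mrowka, \emph{Irreducible 4-manifolds need not be complex}, Ann. of Math. 138 (1993).

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[KM]{KM} P. B. Kronheimer and T. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. 41 (1995).

\bibitem[Le]{Le} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. 118 (1988).

\bibitem[Li]{Li} P. Lisca, \emph{On the Donaldson polynomials of elliptic surfaces}, Math. Ann. 299 (1994).

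\bibitem[LQ]{LQ} T. Liu and Y. Qin, \emph{Seiberg-Witten simple type and the geography of spin four-manifolds}, arXiv:2612.40427.

\bibitem[M1]{M1} C. Manolescu, \emph{Seiberg-Witten-Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. 7 (2003).

\bibitem[M2]{M2} C. Manolescu, \emph{A gluing theorem for the relative Bauer-Furuta invariants}, J. Differential Geom. 76 (2007).

\bibitem[MMR]{MMR} J. Morgan, T. Mrowka and D. Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.

\bibitem[N]{N} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem[S1]{S1} H. Sasahira, \emph{Spin structures on Seiberg-Witten moduli spaces}, arXiv preprint, 2004.

\bibitem[S2]{S2} H. Sasahira, \emph{Instanton Floer homology for lens spaces}, Math. Z. 273 (2013).

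\bibitem[St]{St} R. Stern, \emph{Will we ever classify simply-connected smooth 4-manifolds?}, Clay Math. Proc. 5 (2006).

\bibitem[Sz]{Sz} Z. Szab\'o, \emph{Simply-connected irreducible 4-manifolds with no symplectic structures}, Invent. Math. 132 (1998).

\bibitem[W]{W} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett. 1 (1994).

\end{thebibliography}

\end{document}
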